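\documentclass[11pt]{amsart}

\usepackage{amsthm,amssymb}
\usepackage[unicode]{hyperref}

\title[Optimal separators and $\ell^\infty$-widths]{Optimal separators, $\ell^\infty$-widths, and Poisson races}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{intuition}[theorem]{Intuition}
\newtheorem{question}[theorem]{Question}

\newcommand\abs[1]{\left\lvert{#1}\right\rvert}
\newcommand\norm[1]{\left\lVert{#1}\right\rVert}
\newcommand\bR{\mathbb R}
\newcommand\bZ{\mathbb Z}
\newcommand\bT{\mathbb T}
\newcommand\bE{\mathbb E}
\newcommand\bF{\mathbb F}
\newcommand\cH{\mathcal H}
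\DeclareMathOperator\vol{vol}
\DeclareMathOperator\rk{rk}

\begin{document}

\begin{abstract}
  Avvakumov and Nabutovsky showed that a closed $k$-dimensional submanifold $M\subset\bR^n$ can be mapped to a $(k-1)$-dimensional polyhedron so that no coordinate of any point changes by more than $C\sqrt k\,\vol(M)^{1/k}$. They removed the factor $\sqrt k$ for hypersurfaces. We remove it in every codimension: a displacement of $4\pi\vol(M)^{1/k}$ suffices for all $k$ and $n$, and this is optimal up to the value of the constant. Hence every essential $M$ has a noncontractible loop inside an axis-parallel cube of side $8\pi\vol(M)^{1/k}$. The proof constructs periodic separators of codimension $k$ and volume less than $(8\pi)^k\binom nk^{1/2}$ from the ties in $k$ independent Poisson races. The same separators determine, up to a factor exponential in $\min(k,n-k)$, the least volume of a subset of the $n$-torus that meets every nontrivial $k$-cycle.
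\end{abstract}

\maketitle

\section{Introduction}

A $k$-dimensional set of small volume lies close to a set of dimension $k-1$. This principle goes back to the deformation theorem of Federer and Fleming~\cite{FF}, and it underlies Gromov's systolic inequality~\cite{Gromov} and the later bounds on Urysohn width~\cite{Guth,Papasoglu,Nabutovsky}. In the Federer--Fleming argument, the meaning of ``close'' deteriorates with the ambient dimension. The later arguments remove that dependence, but their constants grow with $k$.

This paper concerns a form of the principle in which both dimensions can be removed from the constant. For a compact set $Z\subset\bR^n$, define the \emph{$\ell^\infty$-width}
\begin{equation*}
  W_{k-1}(Z)=\inf_\varphi\,\max_{x\in Z}\norm{\varphi(x)-x}_\infty,
\end{equation*}
where $\varphi$ ranges over continuous maps from $Z$ to polyhedra in $\bR^n$ of dimension at most $k-1$. Volume is always Euclidean. Avvakumov and Nabutovsky~\cite{AN} proved that a closed $k$-dimensional submanifold $M\subset\bR^n$ satisfies
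\begin{equation*}
  W_{k-1}(M)\le C\sqrt k\,\vol(M)^{1/k},
\end{equation*}
and that $C\sqrt k$ can be replaced by $\sqrt3$ when $n=k+1$. To our knowledge, these are the best previous bounds. They leave open whether any growth in $k$ is needed in higher codimension.

The paper has three results. The first settles this problem. Theorem~\ref{thm:width} gives
\begin{equation}\label{eq:main}
  W_{k-1}(Z)\le 4\pi\vol(Z)^{1/k}
\end{equation}
for every compact $k$-rectifiable set $Z\subset\bR^n$. The boundary of a cube shows that, for every $k$, the constant must be at least $1/8$. As a consequence, an essential submanifold has a noncontractible loop in a cube of side $8\pi\vol(M)^{1/k}$ (Corollary~\ref{cor:systole}). The side obtained in~\cite{AN} is $C\sqrt k\,\vol(M)^{1/k}$ in general and $4\vol(M)^{1/k}$ for hypersurfaces.

The second result counts homology classes. A $k$-dimensional subset $Z$ of the torus $\bT^n=\bR^n/\bZ^n$ carries at most $(8\pi)^k\vol(Z)$ independent classes of $H_k(\bT^n)$, however large $n$ is (Theorem~\ref{thm:rank}).

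The third result concerns periodic foams. Let $A(n,k)$ be the infimum of the volumes of $(n-k)$-dimensional subsets of $\bT^n$ that meet every homologically nontrivial $k$-cycle. The coordinate subtori give $A(n,k)\le\binom nk$. For loops, the problem arose in the study of parallel repetition~\cite{FKO}. Building on work of Raz~\cite{Raz}, Kindler, O'Donnell, Rao, and Wigderson~\cite{KORW} showed that the correct order is $\sqrt n$ instead of $n$; see also Alon and Klartag~\cite{AK}. Theorem~\ref{thm:foam} gives, for $1\le k\le n-1$,
\begin{gather*}
  \binom nk^{1/2}\le A(n,k)\le(8\pi)^k\binom nk^{1/2},\\
  (8\pi)^{-k}\binom nk\le A(n,n-k)\le\binom nk.
\end{gather*}
Thus the square-root saving persists for sets of any fixed codimension, and it disappears for sets of any fixed dimension.

\subsection*{The approach through separators.}
We follow the strategy of~\cite{AN}. One constructs a periodic set of codimension $k$, called a separator, whose complement can be pushed a short distance into a $(k-1)$-dimensional polyhedron. One then moves the separator off $Z$ by a random isometry of $\ell^\infty_n$. Higher-codimension foams and the kinematic estimate for these isometries (Lemma~\ref{lem:kinematic} below) were both introduced in~\cite{AN}.

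The resulting constant is determined by the volume of the separator, as Table~\ref{tab:compare} shows. The new ingredient here is a separator that is smaller by a factor of $\sqrt{k!}$, and is optimal up to $C^k$.

\begin{table}[ht]
  \renewcommand\arraystretch{1.6}
  \begin{tabular}{c|c|c}
    separator & volume per unit cube & width constant \\
    \hline
    cubical skeleton & $\binom nk$ & $C\sqrt{n/k}$ \\
    Avvakumov--Nabutovsky & $C^k\sqrt{k!}\,\binom nk^{1/2}$ & $C\sqrt k$ \\
    Theorem~\ref{thm:separator} & $(8\pi)^k\binom nk^{1/2}$ & $4\pi$
  \end{tabular}
  \medskip
  \caption{Upper bounds for separators of codimension $k$ in $\bR^n$, and the constants that they yield in~\eqref{eq:main}. The letter $C$ denotes absolute constants.}
  \label{tab:compare}
\end{table}

\subsection*{Poisson races.}
We obtain the separator from random tilings in which each point belongs to the site whose signal reaches it first. This rule is familiar from rounding by exponential clocks~\cite{BNS}. The speed of a signal is the squared first Dirichlet eigenfunction of the cube, which is the function used in~\cite{KORW,AK}. We compute the volume of ties by a standard method for random tessellations; compare M{\o}ller~\cite{Moller}. The computation is an unsigned counterpart of the integrals over coinciding arrival times by which Berchenko-Kogan and Gawlik represent Whitney and shadow forms~\cite{BKG}.

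A single race gives only the second row of Table~\ref{tab:compare}. To gain the factorial, we divide the coordinates into $k$ blocks, hold an independent race in each block, and keep the points that have $k$ ties in total.

\subsection*{Organization}
Section~\ref{sec:separators} defines separators, estimates the tie sets of one race, and combines $k$ races. Section~\ref{sec:applications} deduces the width inequality and the results on homology, and ends with a discussion of the best constants.

\section{Separators}\label{sec:separators}

\subsection{Subsets of the torus}

\begin{notation}
  Throughout, $1\le k\le n$.
  \begin{itemize}
  \item $\cH^d$ is $d$-dimensional Hausdorff measure for the Euclidean metric on $\bR^n$ or $\bT^n$.
  \item A compact set is \emph{$d$-rectifiable} if it has finite $\cH^d$ measure and is covered, up to an $\cH^d$-null set, by countably many Lipschitz images of $\bR^d$.
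  \item A \emph{polyhedron} in $\bR^n$ is a finite union of convex polytopes. A polyhedron in $\bT^n$ is the image of such a set.
  \item Homology is singular homology with coefficients in a fixed field $\bF$.
  \item $(m)_r=m(m-1)\dotsm(m-r+1)$, with $(m)_0=1$.
  \end{itemize}
\end{notation}

We use one standard consequence of the stratification of subanalytic sets~\cite{BM}. A compact subanalytic set $Y$ of dimension at most $d$ contains a closed set $Y'$, which is a finite union of analytic submanifolds of dimension less than $d$, such that $Y\setminus Y'$ is a possibly empty analytic submanifold of dimension $d$. We call the points of $Y\setminus Y'$ \emph{regular}.

\begin{definition}\label{def:separator}
  A \emph{$k$-separator} is a compact subanalytic set $Y\subset\bT^n$ of dimension at most $n-k$ with the following property. For every compact $K\subset\bT^n\setminus Y$, there is a continuous map
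  \begin{equation*}
    v\colon K\to\left(-\tfrac12,\tfrac12\right)^n
  \end{equation*}
  such that the points $x+v(x)$, for $x\in K$, lie in a polyhedron of dimension at most $k-1$.
\end{definition}

Translations and signed permutations of the coordinates take $k$-separators to $k$-separators.

\begin{definition}
  A compact set $Y\subset\bT^n$ \emph{blocks $k$-cycles} if the map $H_k(\bT^n\setminus Y)\to H_k(\bT^n)$ is zero. We let $A(n,k)$ be the infimum of $\cH^{n-k}(Y)$ over compact $(n-k)$-rectifiable sets $Y$ that block $k$-cycles.
\end{definition}

\begin{proposition}\label{prop:blocks}
  Every $k$-separator blocks $k$-cycles.
\end{proposition}

\begin{proof}
  Let $K$ be the support of a $k$-cycle in the complement of the separator. The homotopy $x+tv(x)$, $0\le t\le1$, moves the cycle into a polyhedron of dimension at most $k-1$, where it is a boundary.
\end{proof}

The rest of this section proves the following theorem.

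\begin{theorem}[Small separators]\label{thm:separator}
  There is a $k$-separator $Y\subset\bT^n$ with
  \begin{equation*}
    \cH^{n-k}(Y)<(8\pi)^k\binom nk^{1/2}.
  \end{equation*}
\end{theorem}

\subsection{A race on the torus}
We first work on a torus $\bT^m$, which will become one block of coordinates. Let
\begin{equation*}
  \rho(x)=\prod_{i=1}^m2\cos^2(\pi x_i).
\end{equation*}
This is a probability density on $\bT^m$. It is positive exactly at the points that have a representative in $(-\frac12,\frac12)^m$.

\begin{definition}[Poisson race]\label{def:race}
  Take a Poisson process on $\bT^m\times(0,\infty)$ whose intensity is Lebesgue measure. We call its points $a=(p_a,t_a)$ \emph{sites}. The \emph{score} and the \emph{arrival time} of $a$ at $x\in\bT^m$ are
  \begin{equation*}
    s_a(x)=\frac{\rho(x-p_a)}{t_a},\qquad \tau_a(x)=\frac1{s_a(x)}\in(0,\infty].
  \end{equation*}
  Let $s(x)=\sup_as_a(x)$. The \emph{winners} at $x$ are the sites with $s_a(x)=s(x)$. For $r\ge0$, the \emph{tie set} $E_r$ consists of the points that have at least $r+1$ winners.
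\end{definition}

For fixed $x$ and $\tau$, the region $\{(p,t):t<\tau\rho(x-p)\}$ has measure $\tau$. Therefore
\begin{equation}\label{eq:void}
  \Pr\bigl(\text{no site arrives at $x$ before time $\tau$}\bigr)=e^{-\tau}.
\end{equation}

\begin{proposition}\label{prop:finite}
  Almost surely, $s$ is positive and continuous, and only finitely many sites $a$ satisfy $s_a(x)\ge\frac12s(x)$ for some $x$. In particular, $E_0=\bT^m$, and every $E_r$ is compact and subanalytic.
\end{proposition}

\begin{proof}
  Consider the $m+1$ sites with the smallest values of $t_a$. Almost surely, for each $i$, their positions have distinct $i$th coordinates. So, at any $x$, the $i$th factor of $\rho(x-p_a)$ vanishes for at most one of these sites. Since there are only $m$ factors, one of the sites has positive score at $x$. By compactness, $s\ge c$ on $\bT^m$ for some $c>0$.

  Since $\rho\le2^m$, a site with $s_a(x)\ge\frac12s(x)$ has $t_a\le2^{m+1}/c$. Almost surely there are finitely many such sites. Thus $s$ is the maximum of finitely many trigonometric polynomials, and $E_r$ is a finite union of sets defined by equalities and weak inequalities among them.
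\end{proof}

\subsection{The volume of the tie sets}

\begin{proposition}\label{prop:ties}
  For $0\le r\le m$,
  \begin{equation*}
    \bE\,\cH^{m-r}(E_r)\le(2\pi)^r\sqrt{\frac{(m)_r}{r+1}}.
  \end{equation*}
  Almost surely, $\dim E_r\le m-r$ for these $r$, and $E_{m+1}$ is empty.
\end{proposition}

The proof uses a second moment calculation, which we do first.

\begin{lemma}\label{lem:moment}
  Let $1\le r\le m$. Let $X_0,\dotsc,X_r$ be independent points of $\bT^m$ with density $\rho$, and set $\sigma_a=\nabla\log\rho(X_a)$. Then
  \begin{equation*}
    \bE\abs{(\sigma_1-\sigma_0)\wedge\dotsb\wedge(\sigma_r-\sigma_0)}^2=(r+1)\,(m)_r\,(2\pi)^{2r}.
  \end{equation*}
\end{lemma}

\begin{proof}
  The coordinates of the vectors $\sigma_a$ are independent copies of $-2\pi\tan(\pi u)$, where $u$ has density $2\cos^2(\pi u)$ on $(-\frac12,\frac12)$. They have mean zero and variance
  \begin{equation*}
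    4\pi^2\int_{-1/2}^{1/2}2\sin^2(\pi u)\,du=4\pi^2.
  \end{equation*}
  Expanding the product gives
  \begin{equation*}
    \bigwedge_{a=1}^r(\sigma_a-\sigma_0)=\sum_{a=0}^r(-1)^a\,\sigma_0\wedge\dotsb\wedge\widehat{\sigma_a}\wedge\dotsb\wedge\sigma_r.
  \end{equation*}
  For $a\ne b$, the inner product of the $a$th and $b$th terms is linear in $\sigma_a$, so it has mean zero. Each term has $\binom mr$ coordinates. Each coordinate is an $r\times r$ determinant with independent centered entries of variance $4\pi^2$, and so has second moment $r!\,(2\pi)^{2r}$. Summing over the coordinates and the $r+1$ terms proves the formula.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ties}]
  The case $r=0$ is immediate, so let $r\ge1$. Consider fixed points $(p_0,t_0),\dotsc,(p_r,t_r)$, and write $\rho_a(x)=\rho(x-p_a)$. On the open set $\Omega$ where all the $\rho_a$ are positive, define
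  \begin{equation*}
    G=\left(\log\frac{\rho_1}{\rho_0},\dotsc,\log\frac{\rho_r}{\rho_0}\right)\colon\Omega\to\bR^r.
  \end{equation*}
  The $r+1$ arrival times at $x$ are finite and equal exactly when $G(x)=y$, where $y_a=\log(t_a/t_0)$. Their common value is then $\tau=t_0/\rho_0(x)$.

  We use the multivariate Mecke formula~\cite[Chapter 4]{LP}. It says that the expectation of a nonnegative sum over ordered tuples of distinct sites is obtained by inserting a fixed tuple into the process, taking the expectation, and integrating the tuple against the intensity. If $r=m+1$, then the image of $G$ is a null set, so the expected number of tuples that tie anywhere at a finite time is zero. Hence $E_{m+1}$ is almost surely empty.

  Now let $r\le m$. By Sard's theorem, for almost every $y$ the set $G^{-1}(y)$ is a possibly empty submanifold of dimension $m-r$. The inserted sites win at a point of this submanifold when no other site arrives there earlier. Each point of $E_r$ is counted by at least $(r+1)!$ ordered tuples. So the Mecke formula, Fubini's theorem, and~\eqref{eq:void} give
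  \begin{equation}\label{eq:mecke}
    \bE\,\cH^{m-r}(E_r)\le\frac1{(r+1)!}\int\left(\int_{G^{-1}(y)}e^{-\tau}\,d\cH^{m-r}\right)\prod_{a=0}^rdp_a\,dt_a.
  \end{equation}

  Fix the $p_a$ and $t_0$. We have $dt_1\dotsm dt_r=t_1\dotsm t_r\,dy$, and $t_a=\tau\rho_a(x)$ on $G^{-1}(y)$. By the coarea formula, integrating the expression in parentheses over $t_1,\dotsc,t_r$ gives
  \begin{equation*}
    \int_\Omega e^{-\tau}\tau^r\rho_1\dotsm\rho_r\,JG\,dx,\qquad JG=\abs{\nabla G_1\wedge\dotsb\wedge\nabla G_r}.
  \end{equation*}
  Next, integrate over $t_0$. For fixed $x$ we have $dt_0=\rho_0(x)\,d\tau$, so the result is
  \begin{equation*}
    r!\int_\Omega\rho_0\rho_1\dotsm\rho_r\,JG\,dx.
  \end{equation*}
  Finally, integrate over the $p_a$. For fixed $x$, the weight $\rho_0\dotsm\rho_r$ makes the points $X_a=x-p_a$ independent with density $\rho$, and $\nabla G_a=\sigma_a-\sigma_0$. Since $\bT^m$ has volume one, \eqref{eq:mecke} becomes
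  \begin{equation*}
    \bE\,\cH^{m-r}(E_r)\le\frac1{r+1}\,\bE\abs{(\sigma_1-\sigma_0)\wedge\dotsb\wedge(\sigma_r-\sigma_0)}.
  \end{equation*}
  The Cauchy--Schwarz inequality and Lemma~\ref{lem:moment} give the stated bound. The claim about dimension follows because a subanalytic set of finite $\cH^{m-r}$ measure has dimension at most $m-r$.
\end{proof}

\subsection{Running $k$ races at once}

\begin{intuition}
  In a race on $\bT^m$, each tie costs a factor of about $\sqrt m$ in volume. So $k$ ties in a single race on $\bT^n$ cost about $n^{k/2}$. If the coordinates are divided among $k$ races, each tie costs only about $\sqrt{n/k}$. The separator must then include every way of distributing $k$ ties among the $k$ races, but there are fewer than $4^k$ of these.
\end{intuition}

\begin{definition}\label{def:Y}
  Write $n=km+h$ with $0\le h<k$. Decompose
  \begin{equation*}
    \bT^n=\bT^{m_1}\times\dotsb\times\bT^{m_k},
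  \end{equation*}
  where $h$ of the $m_i$ equal $m+1$ and the others equal $m$. Run an independent race on each factor, and let $E^i_r$ denote the tie sets of the $i$th race. Define
  \begin{equation*}
    Y=\bigcup_{\substack{r_1+\dotsb+r_k=k\\0\le r_i\le m_i}}E^1_{r_1}\times\dotsb\times E^k_{r_k}.
  \end{equation*}
\end{definition}

\begin{example}
  For $k=1$, the set $Y=E_1$ consists of the walls of a random foam. For $k=2$, it is the union of $E^1_1\times E^2_1$, where both factors lie on a wall, with $E^1_2\times\bT^{m_2}$ and $\bT^{m_1}\times E^2_2$, where one factor lies on a triple junction.
\end{example}

\begin{proposition}\label{prop:isseparator}
  Almost surely, $Y$ is a $k$-separator.
\end{proposition}

\begin{proof}
  By Propositions~\ref{prop:finite} and~\ref{prop:ties}, $Y$ is compact and subanalytic, and its dimension is at most $n-k$. Write points of $\bT^n$ as $x=(x^1,\dotsc,x^k)$, and let $w_i(x)$ be the number of winners of the $i$th race at $x^i$. We have $1\le w_i(x)\le m_i+1$. If $\sum_i(w_i(x)-1)\ge k$, then we can choose integers $0\le r_i\le w_i(x)-1$ with sum $k$, and so $x\in Y$. Thus
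  \begin{equation}\label{eq:few}
    \sum_{i=1}^k\bigl(w_i(x)-1\bigr)\le k-1\qquad\text{for }x\notin Y.
  \end{equation}

  Fix a compact set $K\subset\bT^n\setminus Y$. For $0<\delta<\frac12$, call a site $a$ of the $i$th race a \emph{$\delta$-winner} at $x$ if $s_a(x^i)>(1-\delta)s(x^i)$, where $s$ is the winning score of that race. We claim that, for some $\delta$, \eqref{eq:few} remains true on $K$ when $w_i$ counts $\delta$-winners. Otherwise it fails at points $x_l\in K$ for a sequence $\delta_l\to0$. By Proposition~\ref{prop:finite}, only finitely many sites are involved. After passing to a subsequence, the sets of $\delta_l$-winners at $x_l$ are therefore independent of $l$, and $x_l\to x\in K$. All of these sites are winners at $x$, which contradicts~\eqref{eq:few}.

  Fix such a $\delta$. For a site $a$ of the $i$th race, set
  \begin{equation*}
    \lambda_a(x^i)=\frac{\bigl(s_a(x^i)-(1-\delta)s(x^i)\bigr)_+}{\sum_b\bigl(s_b(x^i)-(1-\delta)s(x^i)\bigr)_+},
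  \end{equation*}
  where $b$ ranges over the sites of that race. The denominator is at least $\delta s(x^i)>0$. So these functions form a finite continuous partition of unity, and $\lambda_a$ is positive exactly where $a$ is a $\delta$-winner.

  Wherever $s_a(x^i)>0$, the point $p_a-x^i$ has a unique representative $u_a(x^i)$ in $(-\frac12,\frac12)^{m_i}$, which depends continuously on $x^i$. Since $u_a$ is bounded, the product $\lambda_au_a$ extends continuously by zero. Define
  \begin{equation*}
    v^i(x^i)=\sum_a\lambda_a(x^i)\,u_a(x^i),\qquad v=(v^1,\dotsc,v^k).
  \end{equation*}
  Then $v$ is continuous and takes values in $(-\frac12,\frac12)^n$.

  Let $\tilde x^i\in[0,1]^{m_i}$ be a lift of $x^i$. Then
  \begin{equation*}
    \tilde x^i+v^i(x^i)=\sum_a\lambda_a(x^i)\bigl(\tilde x^i+u_a(x^i)\bigr).
  \end{equation*}
  Each $\tilde x^i+u_a(x^i)$ is a lift of $p_a$ in $[-\frac12,\frac32]^{m_i}$, and there are finitely many such lifts of the relevant sites. So, for $x\in K$, the point $\tilde x+v(x)$ lies in one of finitely many products of convex hulls. By the choice of $\delta$, each of these products has dimension at most $k-1$.
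\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separator}]
  By stratification and Fubini's theorem, the $\cH^{n-k}$ measure of $\prod_iE^i_{r_i}$ is $\prod_i\cH^{m_i-r_i}(E^i_{r_i})$. The races are independent, so Proposition~\ref{prop:ties} gives
  \begin{equation*}
    \bE\,\cH^{n-k}(Y)\le(2\pi)^k\sum_{\substack{r_1+\dotsb+r_k=k\\0\le r_i\le m_i}}\Bigl(\prod_{i=1}^k(m_i)_{r_i}\Bigr)^{1/2}.
  \end{equation*}
  When the falling factorials are written out, $\prod_i(m_i)_{r_i}$ has $k$ factors. At most $h$ of them equal $m+1$, and the others are at most $m$. So the product is at most $(m+1)^hm^{k-h}=m_1\dotsm m_k$. The sum has at most $\binom{2k-1}k<4^k$ terms. Therefore
  \begin{equation}\label{eq:volY}
    \bE\,\cH^{n-k}(Y)<(8\pi)^k(m_1\dotsm m_k)^{1/2}.
  \end{equation}
  The product $m_1\dotsm m_k$ counts the sets of $k$ coordinates that contain one coordinate from each block, so it is at most $\binom nk$. By Proposition~\ref{prop:isseparator}, some outcome of the races gives a $k$-separator with the required volume.
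\end{proof}

\section{Widths and homology}\label{sec:applications}

\subsection{Moving a separator at random}
Let $g$ be a uniformly random signed permutation of the coordinates, and let $z$ be an independent uniform point of $\bT^n$. The following estimate is a version of the kinematic inequality of~\cite{AN}. We include its short proof.

\begin{lemma}\label{lem:kinematic}
  Let $Z\subset\bT^n$ be compact and $k$-rectifiable, and let $Y\subset\bT^n$ be compact and subanalytic, of dimension at most $n-k$. Almost surely, $Z$ meets $gY+z$ only at regular points of $gY+z$. Moreover,
  \begin{equation*}
    \bE\,\#\bigl(Z\cap(gY+z)\bigr)\le\binom nk^{-1/2}\cH^k(Z)\,\cH^{n-k}(Y).
  \end{equation*}
\end{lemma}

\begin{proof}
  Fix $g$. The points of $Z\cap(gY+z)$ correspond to the preimages of $z$ under the Lipschitz map
  \begin{equation*}
    \Phi\colon Z\times Y\to\bT^n,\qquad\Phi(x,y)=x-gy.
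  \end{equation*}
  The product of $Z$ with a smooth $d$-dimensional submanifold is countably $\cH^{k+d}$-rectifiable, and on it $\cH^{k+d}$ is the product measure~\cite[3.2.23]{Federer}. In particular, $Z\times Y'$ is $\cH^n$-null, and so is its image under $\Phi$. This proves the first claim.

  Let $\xi(x)$ and $\eta(y)$ be unit multivectors spanning the approximate tangent spaces of $Z$ and $Y\setminus Y'$. The Jacobian of $\Phi$ is $\abs{\xi\wedge g\eta}$, so the area formula gives
  \begin{equation*}
    \int_{\bT^n}\#\bigl(Z\cap(gY+z)\bigr)\,dz=\int_Z\int_{Y\setminus Y'}\abs{\xi(x)\wedge g\eta(y)}\,d\cH^{n-k}(y)\,d\cH^k(x).
  \end{equation*}
  Write $g$ as a permutation $\gamma$ followed by sign changes $\varepsilon_1,\dotsc,\varepsilon_n$. In coordinates,
  \begin{equation*}
    \xi\wedge g\eta=\sum_{\abs I=k}\pm\Bigl(\prod_{i\notin I}\varepsilon_i\Bigr)\xi_I\,\eta_{\gamma^{-1}(I^c)},
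  \end{equation*}
  where the signs $\pm$ do not depend on the $\varepsilon_i$. The products $\prod_{i\notin I}\varepsilon_i$ are orthonormal random variables, and $\gamma^{-1}(I^c)$ is a uniformly random set of size $n-k$. Hence
  \begin{equation*}
    \bE\abs{\xi\wedge g\eta}^2=\sum_I\xi_I^2\,\bE\,\eta_{\gamma^{-1}(I^c)}^2=\binom nk^{-1}.
  \end{equation*}
  The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{The width inequality}

\begin{theorem}[Width and volume]\label{thm:width}
  Every compact $k$-rectifiable set $Z\subset\bR^n$ satisfies
  \begin{equation*}
    W_{k-1}(Z)\le4\pi\,\cH^k(Z)^{1/k}.
  \end{equation*}
  The inequality is strict if $\cH^k(Z)>0$.
\end{theorem}

\begin{proof}
  By scaling, it suffices to show that $\cH^k(Z)\le(8\pi)^{-k}$ implies $W_{k-1}(Z)<\frac12$. Let $q\colon\bR^n\to\bT^n$ be the quotient map. The set $K=q(Z)$ is compact and $k$-rectifiable, and $\cH^k(K)\le(8\pi)^{-k}$.

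  Take $Y$ from Theorem~\ref{thm:separator}. By Lemma~\ref{lem:kinematic}, the expected number of points in $K\cap(gY+z)$ is less than one. So one of the $k$-separators $gY+z$ is disjoint from $K$. Let $v$ be the map given by Definition~\ref{def:separator}, and set
  \begin{equation*}
    \varphi(x)=x+v(q(x)),\qquad x\in Z.
  \end{equation*}
  The image of $\varphi$ lies in the union of the integer translates of a polyhedron of dimension at most $k-1$. The image is bounded, so finitely many translates suffice. Finally, $\max_K\norm v_\infty<\frac12$ by compactness.
\end{proof}

\begin{example}\label{eg:cube}
  Let $Z$ be the boundary of $[-\frac12,\frac12]^{k+1}$, so that $\cH^k(Z)=2k+2$. If $\varphi$ moves every point by less than $\frac12$, then the linear homotopy from the inclusion to $\varphi$ avoids the origin. So $\varphi$ is nontrivial in $H_k(\bR^{k+1}\setminus\{0\})$, and it cannot take values in a polyhedron of dimension $k-1$. Thus
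  \begin{equation*}
    \frac{W_{k-1}(Z)}{\cH^k(Z)^{1/k}}\ge\frac1{2(2k+2)^{1/k}}\ge\frac18.
  \end{equation*}
  Theorem~\ref{thm:width} is therefore optimal, up to an absolute constant, for every $k$.
\end{example}

Call a closed connected $k$-manifold $M$ \emph{essential} if its classifying map $M\to K(\pi_1M,1)$ does not factor, up to homotopy, through a complex of dimension less than $k$. Tori, real projective spaces, and all closed aspherical manifolds are examples. The passage from width to loops is Gromov's~\cite{Gromov}.

\begin{corollary}\label{cor:systole}
  An essential smooth $k$-dimensional submanifold $M\subset\bR^n$ contains a loop that is noncontractible in $M$ and lies in an axis-parallel cube of side $8\pi\vol(M)^{1/k}$.
\end{corollary}

\begin{proof}
  Let $R=4\pi\vol(M)^{1/k}$. Theorem~\ref{thm:width} gives an $\epsilon>0$ and a map $\varphi\colon M\to P$ with $\dim P\le k-1$ and $\norm{\varphi(x)-x}_\infty\le R-\epsilon$. Triangulate $P$ by simplices of diameter less than $\epsilon$. For a vertex $w$, let $U_w\subset M$ be the preimage of its open star. Then $U_w$ lies in the cube of side $2R$ centered at $w$.

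  Suppose that every loop in every $U_w$ is contractible in $M$. Then the components of the $U_w$ are evenly covered by the universal cover $\tilde M$. Their sheets form an open cover of $\tilde M$ whose nerve $N$ has dimension at most $k-1$.

  The group $\pi_1M$ acts freely on $N$. Indeed, the vertices of a simplex of $N$ lie over distinct vertices of $P$, so a deck transformation that preserves the simplex preserves a sheet and is trivial. The barycentric coordinates of $\varphi$ define an equivariant map $\tilde M\to N$. The classifying map of $M$ therefore factors, up to homotopy, through $N/\pi_1M$. This contradicts the assumption that $M$ is essential.
\end{proof}

\subsection{Counting homology classes}
A set of large volume may be unable to avoid a separator. The number of intersection points then bounds the amount of homology that the set carries.

\begin{definition}
  For a compact set $Z\subset\bT^n$, let $\rk_k(Z)$ be the minimum, over open sets $U\supset Z$, of the rank of $H_k(U)\to H_k(\bT^n)$.
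\end{definition}

This number is at least the rank of $H_k(Z)\to H_k(\bT^n)$.

\begin{theorem}\label{thm:rank}
  Every compact $k$-rectifiable set $Z\subset\bT^n$ satisfies
  \begin{equation*}
    \rk_k(Z)\le(8\pi)^k\,\cH^k(Z).
  \end{equation*}
\end{theorem}

\begin{proof}
  By Theorem~\ref{thm:separator} and Lemma~\ref{lem:kinematic}, some $k$-separator $Y$ meets $Z$ in $L\le(8\pi)^k\cH^k(Z)$ points, all of them regular points of $Y$. Choose disjoint open neighborhoods $B_1,\dotsc,B_L$ of these points with $(B_l,B_l\cap Y)$ homeomorphic to $(\bR^n,\bR^{n-k})$. The open set
  \begin{equation*}
    U=(\bT^n\setminus Y)\cup B_1\cup\dotsb\cup B_L
  \end{equation*}
  contains $Z$. By excision,
  \begin{equation*}
    H_k(U,U\setminus Y)\cong\bigoplus_{l=1}^LH_k(B_l,B_l\setminus Y)\cong\bF^L.
  \end{equation*}
  Since $U\setminus Y=\bT^n\setminus Y$, the exact sequence of the pair shows that the image of $H_k(\bT^n\setminus Y)$ has codimension at most $L$ in $H_k(U)$. By Proposition~\ref{prop:blocks}, this image maps to zero in $H_k(\bT^n)$. So $H_k(U)\to H_k(\bT^n)$ has rank at most $L$.
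\end{proof}

\begin{example}
  A factor exponential in $k$ is necessary in Theorem~\ref{thm:rank}. The shortest tree joining $(0,0)$, $(1,0)$, and $(0,1)$ has length $\theta=\sqrt{2+\sqrt3}<2$. Its image $\Theta\subset\bT^2$ carries both generators of $H_1(\bT^2)$. By the K\"unneth formula, $\Theta^k\subset\bT^{2k}$ has $\rk_k(\Theta^k)\ge2^k$, while its volume is at most $\theta^k$.
\end{example}

We can now estimate the size of the smallest foam in every dimension.

\begin{theorem}\label{thm:foam}
  For $1\le k\le n-1$,
  \begin{gather}
    \binom nk^{1/2}\le A(n,k)\le(8\pi)^k\binom nk^{1/2},\label{eq:high}\\
    (8\pi)^{-k}\binom nk\le A(n,n-k)\le\binom nk.\label{eq:low}
  \end{gather}
\end{theorem}

\begin{proof}
  The upper bound in~\eqref{eq:high} follows from Theorem~\ref{thm:separator} and Proposition~\ref{prop:blocks}. For the lower bound, let $Y$ be an $(n-k)$-rectifiable set that blocks $k$-cycles, and let $\eta$ be its unit tangent multivector. The set $Y$ meets every translate of every coordinate $k$-torus. So, for each set $J$ of $n-k$ coordinates, the projection $Y\to\bT^J$ is onto, and the area formula gives $\int_Y\abs{\eta_J}\,d\cH^{n-k}\ge1$. Summing over $J$ and using $\sum_J\abs{\eta_J}\le\binom nk^{1/2}$, we obtain $\cH^{n-k}(Y)\ge\binom nk^{1/2}$.

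  For the upper bound in~\eqref{eq:low}, take the union of the $\binom nk$ coordinate $k$-tori through the origin. An $(n-k)$-cycle that avoids them has zero intersection number with a basis of $H_k(\bT^n)$, so it is a boundary by Poincar\'e duality.

  For the lower bound, let $Z$ be a $k$-rectifiable set that blocks $(n-k)$-cycles. Then
  \begin{equation*}
    H_{n-k}(\bT^n)\to H_{n-k}(\bT^n,\bT^n\setminus Z)
  \end{equation*}
  is injective. Poincar\'e--Alexander--Lefschetz duality~\cite[Section VI.8]{Bredon} identifies this map with the restriction $H^k(\bT^n)\to\varinjlim_UH^k(U)$, where $U$ ranges over the open neighborhoods of $Z$. So $H^k(\bT^n)\to H^k(U)$ is injective for every such $U$. Since the coefficients are a field, $H_k(U)\to H_k(\bT^n)$ is onto. Thus $\rk_k(Z)=\binom nk$, and Theorem~\ref{thm:rank} gives the bound.
\end{proof}

\subsection{Towards the best constants}
Let $c_k$ be the smallest constant such that $W_{k-1}(Z)\le c_k\cH^k(Z)^{1/k}$ for all compact $k$-rectifiable sets in all Euclidean spaces. We have shown that $\frac18\le c_k\le4\pi$, and both bounds improve for large $k$.

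For the upper bound, enlarge the ambient space to $\bR^{km}$, carry out the proof of Theorem~\ref{thm:width} there, and project back onto the original coordinates. Using~\eqref{eq:volY} in place of Theorem~\ref{thm:separator}, and noting that $m^k/\binom{km}k\to k!/k^k$ as $m\to\infty$, we find
\begin{equation*}
  c_k\le4\pi\left(\frac{k!}{k^k}\right)^{1/(2k)}.
\end{equation*}
Together with Example~\ref{eg:cube}, this gives
\begin{equation*}
  \frac12\le\liminf_{k\to\infty}c_k\le\limsup_{k\to\infty}c_k\le\frac{4\pi}{\sqrt e}.
\end{equation*}

\begin{question}
  Does $c_k$ converge as $k\to\infty$? Are the boundaries of cubes asymptotically extremal?
\end{question}

\end{document}
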